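\documentclass[12pt,a4paper]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{The largest sets of integers with no $k+1$ pairwise coprime members}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f(n,k)$ denote the size of a largest subset of $\{1,\dots,n\}$ that has no $k+1$ pairwise coprime members, and let $p_i$ denote the $i$th prime. For $0\le j\le k$, let $E_{k,j}(n)$ consist of the integers in $\{1,\dots,n\}$ that are divisible by one of $p_1,\dots,p_{k-j}$ or by two of $p_{k-j+1},\dots,p_{k+j+1}$. We show that for every $k\ge 1$ and every $n\ge p_k$,
\[f(n,k)=\max_{0\le j\le k}|E_{k,j}(n)|.\]
This solves a problem raised by Erd\H os in 1962. We deduce that the multiples of $p_1,\dots,p_k$ form a largest set if $n\ge 5p_k^2$, and also if $n\ge(1+o(1))p_k^2$, which answers a later question of Erd\H os. We also solve the more general problem in which the integers are required to have no small prime factors.
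\end{abstract}

\section{Basic definitions and notation}\label{Intro}

For integers $a$ and $b$, we write $[a,b]$ for the set of integers $i$ with $a\le i\le b$, and we abbreviate $[1,b]$ to $[b]$. A \emph{family} is a set of finite sets of positive integers, and families are written in calligraphic letters. For a family $\mathcal F$ of non-empty sets, $\nu(\mathcal F)$ is the largest number of pairwise disjoint members of $\mathcal F$. The \emph{star} $\mathcal F(i)$ consists of the members of $\mathcal F$ that contain $i$.

The primes are $p_1<p_2<\cdots$, the number of primes not exceeding $x$ is $\pi(x)$, and all logarithms are natural. We pass between integers and sets by means of
\[S(x)=\{i\colon p_i\mbox{ divides }x\}\qquad\mbox{and}\qquad d(A)=\prod_{i\in A}p_i.\]
Thus $x$ and $y$ are coprime if and only if $S(x)\cap S(y)=\emptyset$.

We call a set of positive integers \emph{$k$-admissible} if it does not have $k+1$ pairwise coprime members. Let $f(n,k)$ be the size of a largest $k$-admissible subset of $[n]$. If $n<p_k$, then $[n]$ itself is $k$-admissible, so only $n\ge p_k$ is of interest. For $0\le j\le k$, let
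\begin{align*}
E_k(n)&=\{x\in[n]\colon S(x)\cap[k]\neq\emptyset\},\\
E_{k,j}(n)&=E_{k-j}(n)\cup\{x\in[n]\colon |S(x)\cap[k-j+1,k+j+1]|\ge 2\}.
\end{align*}
A set of pairwise coprime integers has at most $k-j$ members in the first part of $E_{k,j}(n)$ and at most $j$ in the second. So $E_{k,j}(n)$ is $k$-admissible. Note that $E_{k,0}(n)=E_k(n)$.

The problem of determining $f(n,k)$ was posed in 1962 by Erd\H os \cite{E62}, who conjectured that $f(n,k)=|E_k(n)|$ for all $n\ge p_k$. This is easy for $k\le 2$. It was proved for $k=3$ by Choi \cite{Choi} and by Szab\'o and T\'oth \cite{ST}, and for $k=4$ by M\'ocsy and by Chen and Zhou \cite{CZ} (see \cite{KSY}). We will use these results in the form
\begin{equation}\label{smallk}
f(n,k)=|E_k(n)|\quad\mbox{if $k\in[4]$ and $n\ge p_k$.}
\end{equation}
Ahlswede and Khachatrian \cite{AK1} disproved the conjecture for $k=212$; their counterexample is a set $E_{k,j}(n)$ with $j=4$. Using a similar construction, Kiss, S\'andor and Yang \cite{KSY} showed that the conjecture fails for infinitely many $k$ and that $f(n,k)-|E_k(n)|$ is unbounded. After the disproof, Erd\H os asked whether the conjecture holds for $n\ge(1+o(1))p_k^2$, or at least for $n$ sufficiently large in terms of $k$ (see \cite{E95,Bloom}). Ahlswede and Khachatrian \cite{AK2} proved the second, weaker statement. To our knowledge, the first has remained open.

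Here we determine $f(n,k)$ for all $n$ and $k$.

\begin{theorem}\label{mainthm}
If $k\ge1$ and $n\ge p_k$, then
\[f(n,k)=\max_{0\le j\le k}|E_{k,j}(n)|.\]
Moreover, if $n\ge p_{k+1}^2p_{k+2}$, then $f(n,k)=|E_k(n)|$.
\end{theorem}
We prove this in Section~\ref{Proof}. A comparison of the sets $E_{k,j}(n)$ now answers the question of Erd\H os.

\begin{theorem}\label{threshold}
(i) If $k\ge1$ and $n\ge5p_k^2$, then $f(n,k)=|E_k(n)|$.\\
(ii) For every $\varepsilon>0$ there is a $k_0$ such that $f(n,k)=|E_k(n)|$ whenever $k\ge k_0$ and $n\ge(1+\varepsilon)p_k^2$.
\end{theorem}
\textbf{Proof.} By (\ref{smallk}) and Theorem~\ref{mainthm}, we may assume that $k\ge5$ and $n<p_{k+1}^2p_{k+2}$, and it suffices to show that $|E_{k,j}(n)|\le|E_k(n)|$ for each $j\in[k]$. Let
\begin{align*}
K&=[n]\cap\{p_ap_b\colon k<a<b\le k+j+1\},\\
L&=[n]\cap\{p_ap_b\colon k-j<a\le k,\ b\ge k+j+2\}.
\end{align*}
We have $L\subseteq E_k(n)\backslash E_{k,j}(n)$, and the upper bound on $n$ gives $E_{k,j}(n)\backslash E_k(n)=K$. So we need $|K|\le|L|$.

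(i) Since $p_{3k}<5p_k$ (see (\ref{cohen}) below), we have
\[|L|\ge j(2k-j-1)\ge j(k-1)\ge{j+1\choose2}\ge|K|.\]

(ii) By the Prime Number Theorem, $p_t=(t/k+o(1))p_k$ as $k\to\infty$, uniformly for $t\in[3k+1]$. Let $p_ap_b\in K$ with $a<b$. If $j\le\varepsilon k/3$, then
\[p_{a-j}p_{b+j}\le p_kp_{k+2j+1}\le(1+2\varepsilon/3+o(1))p_k^2.\]
If $j>\varepsilon k/3$, then $(a-j)(b+j)\le ab-\varepsilon^2k^2/9$, and hence
\[p_{a-j}p_{b+j}\le p_ap_b-(\varepsilon^2/9-o(1))p_k^2.\]
In both cases, $p_{a-j}p_{b+j}\le n$ if $k$ is large in terms of $\varepsilon$. So $p_ap_b\mapsto p_{a-j}p_{b+j}$ is an injection from $K$ to $L$.~\hfill{$\Box$}\\

The counterexamples in \cite{KSY} have $n>p_k^2$, so $1+\varepsilon$ cannot be replaced by $1$ in part (ii).

The proof of Theorem~\ref{mainthm} rests on the method that Borg \cite{Borg} used for cross-intersecting families. He works inside a compressed hereditary family, shows that sets which conflict at the last element must fill the ground set, and eliminates that element by comparing two alterations, each of which shortens some of these sets and discards others. In our setting, a conflict is a partition of the ground set $[m]$ into $k+1$ sets, and we use $m-1$ alterations. The $i$th one shortens the critical sets that contain $i$ and discards the other critical sets. If none of the alterations preserves the size, then some critical set corresponds to an integer that is close to $n$ and has few prime factors. Together with the partition, this forces $p_m<p_k^{8/3}$, however large $n$ is. With $m$ bounded in this way, a direct comparison with $E_k(n)$ becomes possible.

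Some other ingredients also have earlier sources. Induction on the last element of a compressed hereditary family goes back to Chv\'atal \cite{Chv}. Ahlswede and Khachatrian applied compression to the present problem in \cite{AK2}, and an average over the choice of an element occurs in their method of generating sets \cite{AK4}. The test sets in (\ref{pairs}) and (\ref{progressions}) are standard in the study of matchings in compressed families; see Frankl \cite{F}.

The next two sections collect what we need about compression and about primes.

\section{The compression operation}\label{Compsection}

Let $i<j$ be positive integers. For a set $A$, let $\delta_{i,j}(A)=(A\backslash\{j\})\cup\{i\}$ if $j\in A$ and $i\notin A$, and let $\delta_{i,j}(A)=A$ otherwise. The \emph{left-compression} $\Delta_{i,j}$ (see \cite{F}) is given by
\[\Delta_{i,j}(\mathcal F)=\{\delta_{i,j}(A)\colon A\in\mathcal F\}\cup\{A\in\mathcal F\colon\delta_{i,j}(A)\in\mathcal F\}.\]
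It replaces each member $A$ by $\delta_{i,j}(A)$ unless that set is already a member. A family is \emph{compressed} if no left-compression changes it. By replacing elements one at a time, starting from the smallest, we see that if $\mathcal F$ is compressed, $a_1<\dots<a_u$ and $1\le b_1<\dots<b_u$, then
\begin{equation}\label{shift}
\{a_1,\dots,a_u\}\in\mathcal F\mbox{ and }b_i\le a_i\mbox{ for all }i\in[u]\quad\Rightarrow\quad\{b_1,\dots,b_u\}\in\mathcal F.
\end{equation}

Regard $n$ as fixed. For $m\ge1$ and $A\subseteq[m]$, define the \emph{weight}
\[w_m(A)=|\{x\in[n]\colon S(x)\cap[m]=A\}|,\]
and let $w_m(\mathcal F)=\sum_{A\in\mathcal F}w_m(A)$. The non-empty sets of positive weight form the compressed family
\[\mathcal H_m=\{A\subseteq[m]\colon A\neq\emptyset,\ d(A)\le n\},\]
which contains every non-empty subset of each of its members. For $A\subseteq[m-1]$,
\begin{equation}\label{split}
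w_{m-1}(A)=w_m(A)+w_m(A\cup\{m\}).
\end{equation}
The following facts are well known, and we include the short proof.

\begin{lemma}\label{complemma}
If $\mathcal F\subseteq\mathcal H_m$ and $1\le i<j\le m$, then $\Delta_{i,j}(\mathcal F)\subseteq\mathcal H_m$, $w_m(\Delta_{i,j}(\mathcal F))\ge w_m(\mathcal F)$ and $\nu(\Delta_{i,j}(\mathcal F))\le\nu(\mathcal F)$.
\end{lemma}
\textbf{Proof.} The inclusion holds because $\mathcal H_m$ is compressed. If $j\in A$ and $i\notin A$, then replacing every factor $p_j$ by $p_i$ maps the integers counted by $w_m(A)$ injectively to integers counted by $w_m(\delta_{i,j}(A))$. This gives the first inequality.

Let $B_1,\dots,B_t$ be pairwise disjoint members of $\Delta_{i,j}(\mathcal F)$, and suppose that one of them, say $B_1$, is not in $\mathcal F$. Then $i\in B_1$, $j\notin B_1$ and $(B_1\backslash\{i\})\cup\{j\}\in\mathcal F$. For $u\ge2$, we have $i\notin B_u$, and hence $B_u,\delta_{i,j}(B_u)\in\mathcal F$. So interchanging $i$ and $j$ turns $B_1,\dots,B_t$ into $t$ pairwise disjoint members of $\mathcal F$.~\hfill{$\Box$}\\

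A left-compression that changes a finite family $\mathcal F$ decreases $\sum_{A\in\mathcal F}\sum_{a\in A}a$. Thus finitely many left-compressions turn $\mathcal F$ into a compressed family.

\section{Estimates involving primes}\label{Primes}

Let $\Phi(x,y)$ be the number of positive integers up to $x$ that have no prime factor $p\le y$. We use three kinds of published inequalities. Cohen \cite{Cohen} proved that for positive integers $a\le b$,
\begin{equation}\label{cohen}
p_{ab}<p_ap_b\quad\mbox{unless $(a,b)$ is $(3,4)$ or $(4,4)$.}
\end{equation}
Rosser and Schoenfeld \cite{RS} proved that
\begin{gather}
\pi(x)>\frac{x}{\log x}\quad(x\ge17),\qquad\quad\pi(x)<\frac{1.26x}{\log x}\quad(x>1),\label{rspi}\\
\sum_{p\le x}\log p>x\left(1-\frac1{\log x}\right)\quad(x\ge41),\label{rstheta}
\end{gather}
where the sum is over primes. Fan proved in \cite{Fan1} and \cite{Fan2}, respectively, that
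\begin{align}
\Phi(x,y)&<\frac{x}{\log y}\qquad(2\le y\le x),\label{fanup}\\
\Phi(x,y)&>\frac{0.4x}{\log y}\qquad(7\le y\le x^{2/3}).\label{fanlow}
\end{align}

Our first lemma concerns the sets on which the alterations can lose weight.

\begin{lemma}\label{ratio}
Let $m>25$ and $q=p_m$. If $G$ is a non-empty subset of $[m-1]$ such that
\begin{equation}\label{bad}
|G|\,w_{m-1}(G)<(m-1)\,w_m(G\cup\{m\}),
\end{equation}
then $n<7q^{\sqrt m+1}$.
\end{lemma}
\textbf{Proof.} Let $g=|G|$ and $t=n/(q\,d(G))$. Since $w_m(G\cup\{m\})>0$, we have $t\ge1$. As $n\le tq^{g+1}$, it suffices to show that $t<7$ and $g<\sqrt m$.

Let $P=\{p_i\colon i\in G\mbox{ or }i\ge m\}$. Call a positive integer a \emph{$P$-number} if all its prime factors are in $P$. Let $\rho(u)$ be the number of primes in $P$ up to $u$, and let $\Psi(u)$ be the number of $P$-numbers up to $u$. Dividing by $d(G)$ and by $q\,d(G)$, respectively, we get $w_{m-1}(G)=\Psi(qt)$ and $w_m(G\cup\{m\})=\Psi(t)$. So (\ref{bad}) says that
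\begin{equation}\label{bad2}
g\Psi(qt)<(m-1)\Psi(t).
\end{equation}

Let $u\ge3$. By (\ref{cohen}), $\pi(qu)\ge m\pi(u)$, and hence
\begin{equation}\label{rholow}
\rho(qu)\ge\pi(qu)-(m-1)\ge(m-1)(\pi(u)-1).
\end{equation}
If $u<q$, then $\rho(u)\le g$, while $g(\pi(u)-1)$ is at least $g$, and is at least $g+2$ when $u\ge7$. If $u\ge q$, then
\[\rho(u)+2=g+\pi(u)-m+3\le g+\pi(u)-2\le g(\pi(u)-1).\]
Together with (\ref{rholow}), these observations give
\begin{align}
g\rho(qu)&\ge(m-1)\rho(u)&&(u\ge3),\label{r3}\\
g\rho(qu)&\ge(m-1)(\rho(u)+2)&&(u\ge7).\label{r7}
\end{align}

Suppose $t\ge7$. Each $P$-number other than $1$ can be written uniquely as $vp$, where $p$ is its largest prime factor and $v$ is a $P$-number. Let $c_v$ be the number of primes in $P$ that are smaller than the largest prime factor of $v$, with $c_1=0$. Then, for $u\ge1$,
\begin{equation}\label{fibres}
\Psi(u)=1+\sum_v\max\{0,\rho(u/v)-c_v\},
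\end{equation}
the sum being over all $P$-numbers. Let $V$ consist of $1$ and the $P$-numbers $v\le t/3$ with $\rho(t/v)>c_v$. If $vp\le t$ and $v>t/3$, then $p=2$, so $v$ is a power of $2$ with $t/3<v\le t/2$. There is at most one such $v$. Therefore
\[\Psi(t)\le2+\sum_{v\in V}(\rho(t/v)-c_v).\]
We apply (\ref{r7}) for $v=1$ and (\ref{r3}) for the other members of $V$. Since $g\le m-1$, we obtain
\[(m-1)\Psi(t)\le g\sum_{v\in V}(\rho(qt/v)-c_v)\le g\Psi(qt)\qquad\mbox{(by (\ref{fibres})),}\]
which contradicts (\ref{bad2}). So $t<7$.

Suppose $3\le t<7$. Then $\Psi(t)\le6$, and $\Psi(qt)\ge\rho(3q)\ge m-1$ by (\ref{rholow}). So (\ref{bad2}) gives $g\le5<\sqrt m$.

Finally, suppose $t<3$. Then $\Psi(t)\in\{1,2\}$. The $g$ primes $p_i$ with $i\in G$ are counted by $\Psi(qt)$. If $\Psi(t)=2$, then $2\in P$ and $t\ge2$, so their doubles are counted too. Thus $\Psi(qt)\ge g\Psi(t)$, and (\ref{bad2}) gives $g<\sqrt m$.~\hfill{$\Box$}\\

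The second lemma will bound the number of integers that an optimal set can have outside $E_k(n)$.

\begin{lemma}\label{gain}
Let $k\ge5$, $s\in[k]$ and $n\ge p_{k+1}^2p_{k+2}$. Let $z=p_k$, $r=s+1$ and $\sigma=\sum_{a=k-s+1}^k1/p_a$. Let $R$ be the set of integers $x\in[n]\backslash E_k(n)$ such that $|S(x)\cap[k+jr]|\ge j+1$ for some $j\ge1$. Then
\[|R|<\frac{0.15\,\sigma n}{\log z}.\]
\end{lemma}
\textbf{Proof.} For $j\ge1$, let $I_j=[k+(j-1)r+1,k+jr]$. Let $\mathcal B_j$ be the family of $(j+1)$-element subsets of $[k+1,k+jr]$ that have at least two elements in $I_j$, and let $e_j=\sum_{B\in\mathcal B_j}1/d(B)$. Given $x\in R$, take the least $j$ as in the definition of $R$. Then $|S(x)\cap[k+(j-1)r]|\le j-1$, so the $j+1$ smallest elements of $S(x)$ form a member of $\mathcal B_j$. Hence
\[|R|\le\sum_{j\ge1}\sum_{B\in\mathcal B_j}\Phi(n/d(B),z).\]

Let $B\in\mathcal B_1$. We first check that $n/d(B)>\log z$. We have $d(B)\le p_{2k}p_{2k+1}$. For $z=11,13,17$, this shows that $n/d(B)$ is at least $2873/899$, $5491/1517$, $8303/2021$, respectively, so $n/d(B)>3>\log z$. For $z\ge19$, we use $p_{2k}<3z$ and $p_{2k+1}<p_{2k+2}<3p_{k+1}$, which follow from (\ref{cohen}), to get
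\[\frac n{d(B)}>\frac{p_{k+1}p_{k+2}}{9z}\ge\frac{(z+2)(z+6)}{9z}>\frac{z+8}9>\log z.\]
It follows that $\Phi(n/d(B),z)\le n/(d(B)\log z)$. Indeed, this is (\ref{fanup}) if $n/d(B)\ge z$, and otherwise the left-hand side is $1$. Using the trivial bound $\Phi(x,z)\le x$ for $j\ge2$, we obtain
\begin{equation}\label{Rbound}
|R|\le n\left(\frac{e_1}{\log z}+\sum_{j\ge2}e_j\right).
\end{equation}

Let $c=z+1/2$ and $\beta=r/c$, and let $y_j=1+3j\beta$ for $j\ge0$. Every prime larger than $3$ is congruent to $\pm1$ modulo $6$, so $p_{k+u}\ge z+3u-1$ for $u\ge1$. Now $z+3u-1$ is the mean of $c+3(u-1)$ and $c+3u$. Thus, by the convexity of $1/x$,
\[\sum_{a=k+1}^{k+jr}\frac1{p_a}\le\frac13\int_c^{c+3jr}\frac{dx}x=\frac{\log y_j}3,\]
and, by two applications of the inequality of arithmetic and geometric means,
\[\sum_{\substack{a,b\in I_j\\a<b}}\frac1{p_ap_b}\le\frac s2\sum_{a\in I_j}\frac1{p_a^2}\le\frac s2\sum_{u=(j-1)r+1}^{jr}\frac1{(c+3(u-1))(c+3u)}=\frac{s\beta}{2c\,y_{j-1}y_j}.\]
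Each member of $\mathcal B_j$ is the disjoint union of a $2$-element subset of $I_j$ and a $(j-1)$-element subset of $[k+1,k+jr]$. So
\begin{equation}\label{ej}
e_j\le\frac{s\beta}{2c}\cdot\frac{(\log y_j)^{j-1}}{3^{j-1}(j-1)!\,y_{j-1}y_j}.
\end{equation}

For every real $t\ge0$ and every integer $a\ge1$, we have $t^ae^{-t}/a!\le a^ae^{-a}/a!\le1/e$. Taking $t=\frac32\log y_j$ gives $(\log y_j)^a/a!\le(2/3)^ay_j^{3/2}/e$. Also, for $j\ge2$, $y_{j-1}^2\ge1+6(j-1)\beta\ge y_j$. Therefore (\ref{ej}) gives
\begin{equation}\label{esum}
e_1\le\frac{s\beta}{2c(1+3\beta)},\qquad\sum_{j\ge2}e_j\le\frac{s\beta}{2c}\cdot\frac1e\sum_{j\ge2}\left(\frac29\right)^{j-1}=\frac{s\beta}{2c}\cdot\frac2{7e}.
\end{equation}
By (\ref{rspi}), $\beta\log z\le(k+1)(\log z)/z<1.26+(\log z)/z<1.5$. Since $3/(7e)<0.16$, (\ref{Rbound}) and (\ref{esum}) yield
\begin{equation}\label{Rbound2}
|R|\le\frac n{\log z}\cdot\frac s{2c}\left(\frac\beta{1+3\beta}+0.16\right).
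\end{equation}

It remains to compare $s/c$ with $\sigma$. Since $k\ge5$, we have $z\ge2k+1$, and hence $p_{k-i}\le z-2i$ for all $i\in[0,k-1]$. So the mean of $p_{k-s+1},\dots,p_k$ is at most
\[z-s+1=c(1-\beta)+1.5\le c(1.14-\beta)\qquad\mbox{(as $c\ge11.5$).}\]
By convexity, $s/c\le\sigma(1.14-\beta)$. Substituting this in (\ref{Rbound2}), we get
\[|R|\le\frac{\sigma n}{\log z}\cdot\frac{(1.14-\beta)(1.48\beta+0.16)}{2(1+3\beta)}.\]
The last fraction is less than $0.15$, because
\[0.3(1+3\beta)-(1.14-\beta)(1.48\beta+0.16)=1.48\beta^2-0.6272\beta+0.1176\]
and this quadratic has negative discriminant.~\hfill{$\Box$}

\section{Proof of Theorem~\ref{mainthm}}\label{Proof}

Theorem~\ref{mainthm} is the case $h=0$ of the following result, in which the multiples of the first $h$ primes are prescribed to be in the set.

\begin{theorem}\label{main}
Let $k\ge1$, $0\le h\le k$ and $n\ge p_k$. If $M$ is the size of a largest $k$-admissible subset of $[n]$ that contains $E_h(n)$, then
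\[M=\max_{0\le j\le k-h}|E_{k,j}(n)|.\]
Moreover, if $n\ge p_{k+1}^2p_{k+2}$, then $M=|E_k(n)|$.
\end{theorem}
\textbf{Proof.} For $j\le k-h$, the set $E_{k,j}(n)$ is $k$-admissible and contains $E_h(n)$, so $M\ge|E_{k,j}(n)|$. If $M=|E_k(n)|$, then we are done. Thus we assume that
\begin{equation}\label{assume}
M>|E_k(n)|.
\end{equation}
By (\ref{smallk}), $k\ge5$. We must show that $n<p_{k+1}^2p_{k+2}$ and that $M\le|E_{k,j}(n)|$ for some $j\le k-h$.

We begin by translating the problem into one about families. For $m\ge k$, call a family $\mathcal F\subseteq\mathcal H_m$ \emph{$m$-feasible} if $\nu(\mathcal F)\le k$ and $\{i\}\in\mathcal F$ for each $i\in[h]$. Let $M_m$ be the largest value of $w_m(\mathcal F)$ over the $m$-feasible families, and call those attaining it \emph{$m$-optimal}. Adding a superset of a member does not increase $\nu$, and all members of $\mathcal H_m$ have positive weight. So, for an $m$-optimal family $\mathcal F$,
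\begin{equation}\label{up}
A\in\mathcal F\mbox{ and }A\subseteq B\in\mathcal H_m\quad\Rightarrow\quad B\in\mathcal F.
\end{equation}
Hence the $k$-admissible set $\{x\in[n]\colon S(x)\cap[m]\in\mathcal F\}$, which has size $M_m$, contains $E_h(n)$. So $M_m\le M$.

Conversely, let $Y$ be a $k$-admissible set of size $M$ with $E_h(n)\subseteq Y\subseteq[n]$. If $1\in Y$, then $Y\backslash\{1\}$ has no $k$ pairwise coprime members. In that case $p_i\notin Y$ for some $i\in[k]$, and replacing $1$ by $p_i$ keeps $Y$ $k$-admissible. So we may assume that $1\notin Y$. Then $\{S(y)\colon y\in Y\}$ is $\pi(n)$-feasible and has weight at least $M$. Thus $M_{\pi(n)}=M$.

From now on, $m$ is the least integer such that $m\ge k$ and $M_m=M$. Since $M_k\le|E_k(n)|$, (\ref{assume}) gives $m>k$. Left-compressions preserve the property of containing $\{1\},\dots,\{h\}$, so Lemma~\ref{complemma} provides a compressed $m$-optimal family $\mathcal F$. Let $\mathcal U$ be the family of all finite sets of positive integers that contain a member of $\mathcal F$. Then $\mathcal U$ is compressed and $\nu(\mathcal U)\le k$. By (\ref{up}), we can write
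\[X=\{x\in[n]\colon S(x)\cap[m]\in\mathcal F\}=\{x\in[n]\colon S(x)\in\mathcal U\}.\]
We have $|X|=M$, so (\ref{assume}) becomes
\begin{equation}\label{gainloss}
|X\backslash E_k(n)|>|E_k(n)\backslash X|.
\end{equation}

The $1$-element members of $\mathcal U$ are those of $\mathcal F$, and they are $\{1\},\dots,\{\ell\}$ for some $\ell\in[h,k]$. If $\ell=k$, then every member of $\mathcal U$ intersects $[k]$, so $X\subseteq E_k(n)$, contrary to (\ref{gainloss}). Thus $s=k-\ell$ satisfies $1\le s\le k-h$. We distinguish two cases.\medskip

\noindent\textit{Case 1: $n<p_{k+1}^2p_{k+2}$.} The $k+1$ sets
\begin{equation}\label{pairs}
\{1\},\dots,\{\ell\}\quad\mbox{and}\quad\{k+1-j,k+2+j\}\quad(0\le j\le s)
\end{equation}
are pairwise disjoint. So $\{k+1-j,k+2+j\}\notin\mathcal U$ for some $j\in[0,s]$. By (\ref{shift}),
\begin{equation}\label{nopair}
\{a,b\}\notin\mathcal U\quad\mbox{whenever $k+1-j\le a<b$ and $b\ge k+2+j$.}
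\end{equation}
We show that $X\subseteq E_{k,j}(n)$, which settles this case.

Suppose $x\in X\backslash E_{k,j}(n)$. All elements of $S(x)$ are at least $k+1-j>\ell$, and at most one of them is less than $k+2+j$. So $|S(x)|\ge2$, and then $|S(x)|\ge3$ by (\ref{nopair}). Hence
\[n\ge p_{k+1-j}\,p_{k+j+2}\,p_{k+j+3}.\]
In particular, $j\ge1$. By (\ref{cohen}) and (\ref{nopair}), $p_{k+1-j}p_b\in E_k(n)\backslash X$ for every $b$ with $k+j+2\le b\le(k+j+2)(k+j+3)$. So $|E_k(n)\backslash X|\ge(k+j+2)^2$.

On the other hand, each member of $X\backslash E_k(n)$ has at least two distinct prime factors, and all its prime factors exceed $p_k$. Since $n<p_{k+1}^2p_{k+2}$, it is of the form $p_ap_b$ with $k<a<b$, and (\ref{nopair}) gives $b\le k+j+1$. So $|X\backslash E_k(n)|\le{j+1\choose2}$. This contradicts (\ref{gainloss}).\medskip

\noindent\textit{Case 2: $n\ge p_{k+1}^2p_{k+2}$.} We show that this case cannot occur. Let $z=p_k$ and $q=p_m$.

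We first carry out the alterations. Let
\[\mathcal F_0=\{A\in\mathcal F\colon m\notin A\},\qquad\mathcal G=\{G\subseteq[m-1]\colon G\cup\{m\}\in\mathcal F,\ G\notin\mathcal F\}.\]
Since $m>\ell$, $\emptyset\notin\mathcal G$, and hence $\mathcal G\subseteq\mathcal H_{m-1}$. Each member of $\mathcal F$ is $A$ or $A\cup\{m\}$ for some $A\in\mathcal F_0$, or is $G\cup\{m\}$ for some $G\in\mathcal G$. Thus, by (\ref{split}),
\begin{equation}\label{Mbound}
M\le w_{m-1}(\mathcal F_0)+\sum_{G\in\mathcal G}w_m(G\cup\{m\}).
\end{equation}
For each $i\in[m-1]$, let $\mathcal F_i=\mathcal F_0\cup\mathcal G(i)$. A collection of pairwise disjoint members of $\mathcal F_i$ includes at most one member of the star $\mathcal G(i)$. Adding $m$ to that member, if there is one, gives equally many pairwise disjoint members of $\mathcal F$. So $\mathcal F_i$ is $(m-1)$-feasible, and $w_{m-1}(\mathcal F_i)<M$ by the choice of $m$. Together with (\ref{Mbound}), this gives
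\[\sum_{G\in\mathcal G(i)}w_{m-1}(G)<\sum_{G\in\mathcal G}w_m(G\cup\{m\}).\]
Summing over $i\in[m-1]$, we obtain
\[\sum_{G\in\mathcal G}|G|\,w_{m-1}(G)<(m-1)\sum_{G\in\mathcal G}w_m(G\cup\{m\}).\]
So we can fix a set $G\in\mathcal G$ that satisfies (\ref{bad}).

Since $\mathcal F$ is $m$-optimal and $G\in\mathcal H_m\backslash\mathcal F$, there are $A_1,\dots,A_k\in\mathcal F$ such that $G,A_1,\dots,A_k$ are pairwise disjoint. Suppose some $i\in[m]$ is in none of these sets. As $\mathcal F$ is compressed and $G\cup\{m\}\in\mathcal F$, we have $G\cup\{i\}\in\mathcal F$, which contradicts $\nu(\mathcal F)\le k$. Therefore
\begin{equation}\label{partition}
\mbox{$G,A_1,\dots,A_k$ form a partition of $[m]$.}
\end{equation}
We draw two bounds on $m$ from this. The first is
\begin{equation}\label{extent}
q<z^{8/3}.
\end{equation}
Suppose instead that $q\ge z^{8/3}$. Since $z\ge11$, we have $q>598$ and $m>25$. Since $z\ge2k+1$, we also have $k+1\le6z/11\le\frac6{11}q^{3/8}$. By (\ref{partition}), $p_1\cdots p_m\le n^{k+1}$. By Lemma~\ref{ratio} and (\ref{rspi}),
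\[\log n<\sqrt m\log q+\log(7q)<\sqrt{1.26\,q\log q}+\log(7q).\]
Thus (\ref{rstheta}) gives
\[1-\frac1{\log q}<\frac{(k+1)\log n}q<\frac6{11}\left(\frac{\sqrt{1.26\log q}}{q^{1/8}}+\frac{\log(7q)}{q^{5/8}}\right).\]
The right-hand side is a decreasing function of $q$ for $q\ge598$, and its value at $598$ is less than $\frac6{11}(1.28+0.16)<0.8$. The left-hand side exceeds $0.84$. This contradiction proves (\ref{extent}).

The second bound is
\begin{equation}\label{room}
\pi(n/z)\ge2.5\,m.
\end{equation}
Suppose $m\le3k+1$. Since $n/z>p_{k+1}p_{k+2}$ and $k\ge5$, (\ref{cohen}) gives
\[\pi(n/z)\ge(k+1)(k+2)\ge2.5(3k+1)\ge2.5\,m.\]
Now suppose $m\ge3k+2$. By (\ref{partition}), the $k+1$ members $G\cup\{m\},A_1,\dots,A_k$ of $\mathcal H_m$ cover the $2k+2$ elements of $[m-2k-1,m]$, and they cover $m$ twice. So one of them contains three of these elements, and hence
\[n\ge p_{m-2k-1}\,p_{m-2k}\,p_{m-2k+1}>z\,p_{m-2k}\,p_{m-2k+1}.\]
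As $m-2k>m/3$ and $m-2k+1\ge k+3\ge8$, (\ref{cohen}) gives $\pi(n/z)>8m/3$. This proves (\ref{room}).

We can now bound $|E_k(n)\backslash X|$ from below. Let $x\ge n/z$ be real. If $x\ge z^4$, then (\ref{extent}) and (\ref{fanlow}) give
\[\Phi(x,q)\ge\Phi(x,z^{8/3})>\frac{0.15\,x}{\log z}.\]
If $x<z^4$, then (\ref{room}) and (\ref{rspi}) give
\[\Phi(x,q)\ge\pi(x)-m\ge0.6\,\pi(x)>\frac{0.6\,x}{\log x}>\frac{0.15\,x}{\log z}.\]
Let $a\in[\ell+1,k]$, and let $y\le n/p_a$ be a positive integer with no prime factor up to $q$. Then $S(p_ay)\cap[m]=\{a\}\notin\mathcal F$, so $p_ay\in E_k(n)\backslash X$. Distinct pairs $(a,y)$ give distinct integers. Thus, with $\sigma=\sum_{a=\ell+1}^k1/p_a$,
\begin{equation}\label{loss}
|E_k(n)\backslash X|\ge\sum_{a=\ell+1}^k\Phi(n/p_a,q)>\frac{0.15\,\sigma n}{\log z}.
\end{equation}

Finally, let $r=s+1$, and let $R$ be as in Lemma~\ref{gain}. We show that $X\backslash E_k(n)\subseteq R$. Suppose $x\in X\backslash E_k(n)$ and $x\notin R$, and let $a_1<\dots<a_u$ be the elements of $S(x)$. Then $|S(x)\cap[k+jr]|\le j$ for all $j\ge0$, so $a_i\ge k+(i-1)r+1=\ell+ir$ for each $i\in[u]$. By (\ref{shift}), the $r$ sets
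\begin{equation}\label{progressions}
\{\ell+b,\ \ell+b+r,\ \dots,\ \ell+b+(u-1)r\}\qquad(b\in[r])
\end{equation}
are in $\mathcal U$. With $\{1\},\dots,\{\ell\}$, they make up $\ell+r=k+1$ pairwise disjoint members of $\mathcal U$, which is impossible.

Therefore, by Lemma~\ref{gain} and (\ref{loss}),
\[|X\backslash E_k(n)|\le|R|<\frac{0.15\,\sigma n}{\log z}<|E_k(n)\backslash X|.\]
This contradicts (\ref{gainloss}).~\hfill{$\Box$}\\

Erd\H os also asked for the size $f_h(n,k)$ of a largest $k$-admissible subset of $[n]$ whose members are divisible by none of $p_1,\dots,p_h$; this is the function $f(n,k,h+1)$ of \cite{AK1}. Ahlswede and Khachatrian determined it for $n$ sufficiently large in terms of $k$ and $h$ \cite{AK2}, and for $k=1$ \cite{AK3}. If $n<p_{k+h}$, then all of $[n]\backslash E_h(n)$ is $k$-admissible. Theorem~\ref{main} covers every other case.

\begin{theorem}\label{general}
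If $k\ge1$, $h\ge0$ and $n\ge p_{k+h}$, then
\[f_h(n,k)=\max_{0\le j\le k}|E_{k+h,j}(n)\backslash E_h(n)|.\]
\end{theorem}
\textbf{Proof.} Let $0\le j\le k$. Any pairwise coprime members of $E_{k+h,j}(n)\backslash E_h(n)$, together with $p_1,\dots,p_h$, are pairwise coprime members of $E_{k+h,j}(n)$. So $E_{k+h,j}(n)\backslash E_h(n)$ is $k$-admissible, and this gives the lower bound. If $Y\subseteq[n]\backslash E_h(n)$ is $k$-admissible, then $Y\cup E_h(n)$ is $(k+h)$-admissible. Theorem~\ref{main}, with $k+h$ in place of $k$, gives the upper bound.~\hfill{$\Box$}

\begin{thebibliography}{99}
\bibitem{AK1} R. Ahlswede and L.H. Khachatrian, On extremal sets without coprimes, Acta Arith. 66 (1994), 89--99.

\bibitem{AK2} R. Ahlswede and L.H. Khachatrian, Maximal sets of numbers not containing $k+1$ pairwise coprime integers, Acta Arith. 72 (1995), 77--100.

\bibitem{AK3} R. Ahlswede and L.H. Khachatrian, Sets of integers and quasi-integers with pairwise common divisor, Acta Arith. 74 (1996), 141--153.

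\bibitem{AK4} R. Ahlswede and L.H. Khachatrian, The complete intersection theorem for systems of finite sets, European J. Combin. 18 (1997), 125--136.

\bibitem{Bloom} T.F. Bloom, Erd\H os Problem \#56, \texttt{https://www.erdosproblems.com/56}.

\bibitem{Borg} P. Borg, A cross-intersection theorem for subsets of a set, Bull. London Math. Soc. 47 (2015), 248--256.

\bibitem{CZ} Y.-G. Chen and X.-F. Zhou, On sequences containing at most 4 pairwise coprime integers, preprint.

\bibitem{Choi} S.L.G. Choi, On sequences containing at most 3 pairwise coprime integers, Trans. Amer. Math. Soc. 183 (1973), 437--440.

\bibitem{Chv} V. Chv\'atal, Intersecting families of edges in hypergraphs having the hereditary property, in: Hypergraph Seminar, Lecture Notes in Math. 411, Springer, 1974, pp. 61--66.

\bibitem{Cohen} J.E. Cohen, Multiplicative inequalities for primes and the prime counting function, Integers 22 (2022), \#A106.

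\bibitem{E62} P. Erd\H os, Remarks on number theory IV (in Hungarian), Mat. Lapok 13 (1962), 228--255.

\bibitem{E95} P. Erd\H os, Some of my favourite problems in number theory, combinatorics, and geometry, Resenhas 2 (1995), 165--186.

\bibitem{Fan1} K. Fan, An inequality for the distribution of numbers free of small prime factors, Integers 22 (2022), \#A26.

\bibitem{Fan2} K. Fan, Numerically explicit estimates for the distribution of rough numbers, J. Number Theory 260 (2024), 120--150; arXiv:2306.03347.

\bibitem{F} P. Frankl, The shifting technique in extremal set theory, in: Surveys in Combinatorics 1987, Cambridge Univ. Press, 1987, pp. 81--110.

\bibitem{KSY} S.Z. Kiss, C. S\'andor and Q.-H. Yang, On a conjecture of Erd\H os about sets without $k$ pairwise coprime integers, SIAM J. Discrete Math. 32 (2018), 2453--2466; arXiv:1705.05730.

\bibitem{RS} J.B. Rosser and L. Schoenfeld, Approximate formulas for some functions of prime numbers, Illinois J. Math. 6 (1962), 64--94.

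\bibitem{ST} C. Szab\'o and G. T\'oth, Maximal sequences not containing 4 pairwise coprime integers (in Hungarian), Mat. Lapok 32 (1985), 253--257.
\end{thebibliography}

\end{document}
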